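\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\OO}{\mathcal O}
\newcommand{\oo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fw}{\mathfrak w}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\nm}[1]{\lVert#1\rVert}

\newtheorem{definition}[subsection]{Definition}
\newtheorem{theorem}[subsection]{Theorem}
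\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}
\title[Spin of primes in function fields]{Short character sums and the spin of a prime in a function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spins of the primes of a global function field are equidistributed, with a power saving, for every automorphism of order at least $3$ and every constant field. This settles the function field case of a problem of Friedlander, Iwaniec, Mazur and Rubin. Their theorem for number fields rests, in degree at least $4$, on a conjecture about short character sums.

As an application, the resultant of $P(t)$ and $P(t+1)$ is equidistributed in $\Fq^\times$ when $P$ runs over the monic irreducible polynomials of large degree, for each fixed odd $q$.
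\end{abstract}

\maketitle

\section{Introduction}

\subsection{}\label{sub:setting}
Let $K$ be a global function field with field of constants $\Fq$, and let $\sigma$ be an automorphism of $K$ of order $n$. We allow $\sigma$ to act non-trivially on $\Fq$. Let $\infty$ be a place of $K$ fixed by $\sigma$; there are infinitely many of these by the Chebotarev density theorem. Let $\OO\subseteq K$ be the ring of functions regular away from $\infty$. For a non-zero ideal $\fa$ of $\OO$ and $\alpha\in\OO$, let $N_\fa(\alpha)\in\Fq$ be the determinant of multiplication by $\alpha$ on $\OO/\fa$. The \emph{spin} of a non-zero element $\alpha\in\OO$ is
\begin{equation}\label{eq:spin}
\spin(\alpha)=N_{\sigma(\alpha)\OO}(\alpha)\in\Fq.
\end{equation}
It is non-zero exactly when $\alpha$ and $\sigma(\alpha)$ are coprime.

\subsection{}
Let $\chi$ be a character of $\Fq^\times$ of order $r\geq2$, extended by $\chi(0)=0$. Then $\chi(\spin(\alpha))$ is the $r$-th power residue symbol of $\alpha$ modulo $\sigma(\alpha)$. For a prime element $\pi$, it tells how $\sigma(\pi)\OO$ decomposes in $K(\pi^{1/r})$. As this extension varies with $\pi$, the Chebotarev density theorem does not describe the distribution of the spin. The problem, raised for number fields by Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}, is to show that the spins of the primes are nevertheless equidistributed.

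\subsection{}
Let $\abs{\cdot}$ be the absolute value on the completion $K_\infty$ such that $\abs{\alpha}=\#(\OO/\alpha\OO)$ for non-zero $\alpha\in\OO$. Let $U^1=\{z\in K_\infty:\abs{z-1}<1\}$. For a class $c\in K_\infty^\times/U^1$, let $\mathcal P(c)$ be the set of prime elements of $\OO$ which lie in $c$. For example, the monic irreducible polynomials of a given degree in $\Fq[t]$ form such a set. When $X=\abs c$ is large, $\#\mathcal P(c)$ is of order $X/\log X$, by the prime divisor theorem for ray classes (cf. \cite[Chapter 9]{Rosen}). Our main result solves the problem for function fields.

\begin{theorem}[see Theorem \ref{thm:main}]\label{thm:intro}
Assume $n\geq3$. For every non-trivial character $\chi$ of $\Fq^\times$ and every class $c\in K_\infty^\times/U^1$ with $\abs c=X$, we have
\begin{equation}\label{eq:intro}
\sum_{\pi\in\mathcal P(c)}\chi(\spin(\pi))\ll X^{1-\frac1{1000n^2}}.
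\end{equation}
The implied constant depends only on $(K,\sigma,\infty)$. The same bound holds, uniformly, when $\pi$ is restricted to an invertible residue class modulo any non-zero ideal of $\OO$.
\end{theorem}

\subsection{}
A symbol of this type first appeared in the work of Friedlander and Iwaniec on primes of the form $a^2+b^4$ \cite{FI}. In \cite[Theorem 1.1]{FIMR}, the analogue of \eqref{eq:intro} is proved for the quadratic spin in a totally real cyclic number field of degree $n\geq3$ whose totally positive units are squares. That theorem assumes a hypothesis called Conjecture $C_n$, which asks for a power saving in sums of a real non-principal character of modulus $Q$ over \emph{every} interval of length $Q^{1/n}$. The bound of Burgess \cite{Burgess} supplies this for $n=3$ and stops just short of $n=4$. Koymans and Milovic \cite{KM} extended the result to Galois number fields and to several automorphisms, again under a conjecture of this form.

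For $\Fq[t]$, Sawin and Shusterman \cite{SS} obtained a power saving on intervals of length $Q^{\eta}$ for squarefree moduli of norm $Q$, provided that $q$ exceeds a constant times $\eta^{-2}$. With $\eta=1/n$, this requires $q$ to be at least of order $n^2$. Neither estimate covers the automorphism $t\mapsto t+1$ of $\mathbb F_p(t)$ for a prime $p\geq5$, where $n=q=p$. Theorem \ref{thm:intro} is unconditional and imposes no relation between $q$ and $n$.

\subsection{}
For the rational function field, the spin is a resultant and we get the following statement.

\begin{corollary}[see Corollary \ref{cor:res}]\label{cor:intro}
Let $q$ be a power of an odd prime $p$ and let $a\in\Fq^\times$. The number of monic irreducible $P\in\Fq[t]$ of degree $N$ with $\Res(P(t+1),P(t))=a$ is
\[
\frac{q^N}{(q-1)N}+O\bigl(q^{N(1-\frac1{1000p^2})}\bigr).
\]
\end{corollary}

The condition $n\geq3$ cannot be removed from Theorem \ref{thm:intro} (cf. Remark \ref{rem:two}). We treat one automorphism at a time, and we prove nothing about number fields.

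\subsection{}
We now outline the proof of Theorem \ref{thm:intro}. Its frame is taken from \cite{FIMR}. The sum over primes is split into linear and bilinear sums, and the bilinear sums are handled by the twisted multiplicativity of the spin. In the linear sums one translates $\alpha$ by $\sigma$-invariant elements. This does not change $W=\alpha-\sigma(\alpha)$, and the reciprocity law turns the spin into a character modulo $W$, summed over an interval of length $Y\asymp X^{1/n}$. It is at this point that \cite{FIMR} invokes Conjecture $C_n$.

We do not estimate this sum for every $W$. Since $W$ takes about $X/Y$ values, it suffices to show that the moduli with a biased interval are fewer than that by a power of $X$. The method of Burgess produces about $Y^2$ short biased intervals from a single one of length $Y$. One usually compares this with a high moment for the given modulus, as in Davenport and Erd\H os \cite{DE}. We sum the moment over \emph{all} moduli instead. The off-diagonal terms then become coefficients of an Euler product which is essentially the $L$-function of a Kummer sheaf on a surface fibred in punctured lines. Deligne's theorem \cite{Weil2} gives square-root cancellation in the modulus, in addition to the cancellation in Weil's bound. The outcome is that only about $X^{1/2}+X/Y^2$ moduli are exceptional, which is enough when $n\geq3$.

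\subsection{}
Section \ref{sec:rs} collects the facts about residue symbols and $L$-functions that we use. In Section \ref{sec:mom}, we estimate the moments summed over all moduli. In Section \ref{sec:short}, we count the exceptional moduli. In Section \ref{sec:spin}, we bound the linear and bilinear sums and deduce Theorem \ref{thm:intro} and Corollary \ref{cor:intro}.

\subsection*{Notation and Conventions}
\begin{enumerate}
\item We fix $K,\sigma,\infty,\OO$ as in \ref{sub:setting} and a character $\chi$ of $\Fq^\times$ of order $r\geq2$. The characteristic of $K$ is $p$.
\item Ideals are non-zero and integral unless they are called fractional. For an ideal $\fa$ of $\OO$, we put $\abs\fa=\#(\OO/\fa)=q^{\deg\fa}$. We write $\rad\,\fa$ for its radical and $\omega(\fa)$ for the number of its prime factors. We call $\fa$ \emph{$r$-free} if no $r$-th power of a prime divides it. The \emph{conjugates} of a prime $\fp$ are the primes $\sigma^i\fp$.
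\item We put $\oo=\OO^\sigma$. This is the ring of functions in $K^\sigma$ which are regular away from the place below $\infty$. For an ideal $\fa$ of $\oo$, we put $\nm\fa=\#(\oo/\fa)$. For $b\in\oo$, we put $\nm b=\nm{b\oo}$ and $\nm0=0$, so that $\abs b=\nm b^n$. The \emph{interval}
\[
I(Y)=\{b\in\oo:\nm b\leq Y\}
\]
is a finite additive group.
\item The parameter $X$ is sufficiently large. The number $\varepsilon>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $(K,\sigma,\infty)$, on $\varepsilon$, and on the integer $j$ of Sections \ref{sec:mom} and \ref{sec:short}.
\item We fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Cohomology groups are taken over an algebraic closure of the ground field, and $e_c$ denotes the Euler characteristic with compact support.
\end{enumerate}

\section{Residue symbols and $L$-functions}\label{sec:rs}

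\subsection{}\label{sub:symbol}
This section contains only standard material. Let $\fa$ be an ideal of $\OO$ and let $\alpha\in K$ be integral at the primes dividing $\fa$. We put
\[
\leg\alpha\fa=\chi(N_\fa(\alpha)).
\]
The symbol is multiplicative in $\alpha$ and in $\fa$, and it depends only on $\alpha$ modulo $\rad\,\fa$. It is zero if $\alpha$ vanishes at a prime dividing $\fa$, and it is an $r$-th root of unity otherwise. By multiplicativity, it extends to fractional ideals supported on primes where $\alpha$ is a unit. We abbreviate $\leg{\alpha}{\beta\OO}$ to $\leg\alpha\beta$, and we put
\[
s(\alpha)=\chi(\spin(\alpha))=\leg{\alpha}{\sigma\alpha}.
\]
Let $\nu$ be a power of $p$ such that $\sigma(a)=a^\nu$ for $a\in\Fq$. Since $N_{\sigma\fa}(\sigma\alpha)=\sigma(N_\fa(\alpha))$, we have
\begin{equation}\label{eq:galois}
\leg{\sigma\alpha}{\sigma\fa}=\leg\alpha\fa^{\nu}.
\end{equation}

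\begin{theorem}[Weil reciprocity, {cf. \cite[Chapter III, no.~4]{Serre}}]\label{thm:rec}
There is a bimultiplicative map $\langle\ ,\ \rangle\colon(K_\infty^\times/U^1)^2\to\Fq^\times$, given by the tame symbol at $\infty$, such that
\begin{equation}\label{eq:rec}
\leg\alpha\beta=\chi(\langle\alpha,\beta\rangle)\leg\beta\alpha
\end{equation}
for all $\alpha,\beta\in K^\times$ whose divisors on $\Spec\OO$ have disjoint supports.
\end{theorem}

The formula \eqref{eq:rec} also holds for non-zero $\alpha,\beta\in\OO$ with a common prime factor, because both sides are then zero.

\subsection{}\label{sub:count}
The rings $\OO$ and $\oo$ have finite unit groups, and each has $O(Y)$ ideals of norm at most $Y$. For a fixed $A$, both $A^{\omega(\fa)}$ and the number of divisors of $\fa$ are $O(\abs\fa^\varepsilon)$, and the same is true in $\oo$. We refer to this as the divisor bound.

For $Y\geq1$ and an ideal $\fa$ of $\oo$, the Riemann--Roch theorem gives
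\begin{equation}\label{eq:RR}
\#I(Y)\asymp Y,\qquad \#(\fa\cap I(Y))=\frac{\#I(Y)}{\nm\fa}+O(1).
\end{equation}
Indeed, the error term vanishes when $Y/\nm\fa$ exceeds a constant, and otherwise both terms are bounded. In particular, there is a constant $C_0\geq1$ such that every ideal $\fa$ of $\oo$ contains a non-zero element $a$ with $\nm a\leq C_0\nm\fa$.

\subsection{}\label{sub:coh}
Let $S$ be a smooth affine variety of pure dimension $d$ over a finite extension $\mathbb F_Q$ of $\Fq$, and let $P$ be a unit on $S$. For an integer $e$, let $\mathcal L_{\chi^e}(P)$ be the Kummer sheaf whose Frobenius trace at a closed point $y$ is $\chi^e(N_{k(y)/\Fq}P(y))$. Besides the Grothendieck trace formula \cite[Rapport]{SGA4h}, we use the following three facts.
\begin{enumerate}
\item[(a)] The group $H^i_c(S,\mathcal L_{\chi^e}(P))$ vanishes for $i<d$. This is Artin's vanishing theorem combined with Poincar\'e duality \cite[Expos\'es XIV, XVIII]{SGA4}.
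\item[(b)] The Frobenius eigenvalues on $H^i_c(S,\mathcal L_{\chi^e}(P))$ have absolute value at most $Q^{i/2}$ \cite[Corollaire 3.3.4]{Weil2}.
\item[(c)] We have $e_c(S,\mathcal L_{\chi^e}(P))=e_c(S)$.
\end{enumerate}
To see (c), consider the $\mu_r$-torsor $y^r=P$ over $S$. An automorphism of order prime to $p$ without fixed points has alternating trace zero on $H^*_c$ by \cite[Theorem 3.2]{DL}. Hence the alternating sum of the cohomology groups of the torsor is a multiple of the regular representation of $\mu_r$, and its isotypic parts have the same virtual dimension.

The next lemma is a form of Littlewood's deduction of the Lindel\"of hypothesis from the Riemann hypothesis (cf. \cite[Theorem 14.2]{Titchmarsh}).

\begin{lemma}\label{lem:lindelof}
Fix $A\geq1$ and $0<\varepsilon<1$. Let $\rho>0$ and let $\gamma_1,\ldots,\gamma_m$ be complex numbers such that
\[
m\leq A\log X,\qquad\abs{\gamma_i}\leq\rho,\qquad\Bigl|\sum_i\gamma_i^d\Bigr|\leq A\rho^dq^{d/2}\quad(d\geq1).
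\]
Then $\prod_i(1-\gamma_iu)^{\pm1}\ll_{A} X^\varepsilon$ for $\abs u\leq\rho^{-1}q^{-\varepsilon}$.
\end{lemma}
\begin{proof}
The absolute value of $\sum_i\log(1-\gamma_iu)$ is at most
\[
\sum_{d\geq1}\min(m,Aq^{d/2})\,q^{-\varepsilon d}\leq\sum_{d\geq1}m^{1-\varepsilon}A^\varepsilon q^{-\varepsilon d/2}\ll_A(\log X)^{1-\varepsilon}.
\]
Exponentiating gives the assertion.
\end{proof}

\begin{lemma}\label{lem:hecke}
Let $\theta\in K^\times$ have valuation $1$ at some prime of $\OO$. Let $\Sigma$ be a set of at most $n+4$ primes of $\OO$, each of norm at most $X$, which contains the zeros and poles of $\theta$ on $\Spec\OO$. Then for $M\leq X$ we have
\[
\sum_{\substack{\abs\fm=M\\ \fm\text{ prime to }\Sigma}}\leg\theta\fm\ll M^{1/2}X^\varepsilon.
\]
\end{lemma}
\begin{proof}
Put $C=\Spec\OO\setminus\Sigma$. The sheaf $\mathcal L_\chi(\theta)$ on $C$ is ramified at a simple zero of $\theta$, so its $H^2_c$ vanishes. By \ref{sub:coh} (a) and the trace formula,
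\[
\sum_{\fm\text{ prime to }\Sigma}\leg\theta\fm u^{\deg\fm}=\det\bigl(1-u\Frob;H^1_c(C,\mathcal L_\chi(\theta))\bigr).
\]
This polynomial has degree $-e_c(C)=O(\log X)$, and its reciprocal roots have absolute value at most $q^{1/2}$. The sum of their $d$-th powers is $O(q^d)$ by the trace formula. We apply Lemma \ref{lem:lindelof} with $\rho=q^{1/2}$, and then Cauchy's estimate on the circle $\abs u=q^{-1/2-\varepsilon}$.
\end{proof}

\section{Moments summed over the moduli}\label{sec:mom}

\subsection{}
The goal of this section is Proposition \ref{prop:moment}. We fix an integer $j\geq1$. For a power $F$ of $q$, let $\mathcal G(F)$ be the set of $r$-free ideals $\fg$ of $\OO$ with $\abs{\rad\,\fg}=F$. The divisor bound gives
\begin{equation}\label{eq:GF}
\#\mathcal G(F)\ll F^{1+\varepsilon}.
\end{equation}
In the following lemma, Weil's bound for each inner sum would give only about $F^{3/2}$.

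\begin{lemma}\label{lem:offdiag}
Let $v_1,\ldots,v_{2j}\in\OO$ satisfy $\abs{v_i}\leq X$, and suppose that some value occurs exactly once among them. Put
\begin{equation}\label{eq:P}
P(x)=\prod_{i\leq j}(x+v_i)\prod_{i>j}(x+v_i)^{r-1}.
\end{equation}
Then for $F\leq X$ we have
\begin{equation}\label{eq:offdiag}
\sum_{\fg\in\mathcal G(F)}\ \sum_{x\in\OO/\rad\,\fg}\leg{P(x)}{\fg}\ll FX^\varepsilon.
\end{equation}
\end{lemma}
\begin{proof}
For a prime $\fp$ of $\OO$, put
\[
A(\fp)=\sum_{e=1}^{r-1}\sum_{x\in\OO/\fp}\leg{P(x)}{\fp}^e.
\]
Write $F=q^m$. By the Chinese remainder theorem, the left side of \eqref{eq:offdiag} is the coefficient of $u^m$ in
\[
Z(u)=\prod_\fp\bigl(1+A(\fp)u^{\deg\fp}\bigr).
\]
By Cauchy's estimate, it suffices to show that $Z(u)$ is holomorphic and $O(X^{\varepsilon})$ on the disc $\abs u\leq q^{-1-\varepsilon}$.

Let $w\leq2j$ be the number of distinct values among the $v_i$, and let $D$ be the product of their pairwise differences. Then $D\neq0$ and $\abs D\leq X^{2j^2}$. Put
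\[
C=\Spec\OO[1/D],\qquad S=\Spec\OO[1/D][x,1/P],\qquad\mathcal L=\bigoplus_{e=1}^{r-1}\mathcal L_{\chi^e}(P).
\]
Thus $S$ is a smooth affine surface over $\Fq$. It is the complement of $w$ disjoint sections in the affine line over $C$. Let $f\colon S\to C$ be the projection.

On each geometric fibre of $f$, the polynomial $P$ has a root of multiplicity $1$ or $r-1$. Every summand of $\mathcal L$ is ramified at this root. By \ref{sub:coh} and proper base change, $R^if_!\mathcal L=0$ for $i\neq1$. Moreover, the stalk of $\mathcal F=R^1f_!\mathcal L$ at a prime $\fp\nmid D$ has dimension $(r-1)(w-1)$, and its Frobenius eigenvalues have absolute value at most $\abs\fp^{1/2}$. The trace formula on the fibre gives
\begin{equation}\label{eq:Ap}
A(\fp)=-\Tr(\Frob_\fp;\mathcal F_{\bar\fp})\qquad(\fp\nmid D).
\end{equation}

Put $H^i=H^i_c(S,\mathcal L)=H^{i-1}_c(C,\mathcal F)$. This group vanishes unless $i=2$ or $3$. The trace formula on $C$ therefore gives
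\begin{equation}\label{eq:E}
E(u):=\prod_{\fp\nmid D}\det(1-u^{\deg\fp}\Frob_\fp;\mathcal F_{\bar\fp})=\frac{\det(1-u\Frob;H^3)}{\det(1-u\Frob;H^2)}.
\end{equation}
The dimension of $H^3=H^2_c(C,\mathcal F)$ is at most the generic rank of $\mathcal F$, so it is $O(1)$. By \ref{sub:coh} (b), the numerator of \eqref{eq:E} is $O(1)$ on our disc. By \ref{sub:coh} (c),
\[
\dim H^2-\dim H^3=(r-1)(1-w)\,e_c(C)=O(\log X).
\]
The eigenvalues on $H^2$ have absolute value at most $q$. For $d\geq1$ we have
\[
\Tr(\Frob^d;H^2)=\Tr(\Frob^d;H^3)-\sum_{y\in C(\mathbb F_{q^d})}\Tr(\Frob_y;\mathcal F_{\bar y})=O(q^{3d/2}).
\]
Hence Lemma \ref{lem:lindelof} applies to the denominator of \eqref{eq:E} with $\rho=q$. It shows that $E(u)$ is holomorphic and $O(X^\varepsilon)$ on the disc.

It remains to compare $Z$ with $E$. We have
\[
\frac{Z(u)}{E(u)}=\prod_{\fp\mid D}\bigl(1+A(\fp)u^{\deg\fp}\bigr)\prod_{\fp\nmid D}\frac{1+A(\fp)u^{\deg\fp}}{\det(1-u^{\deg\fp}\Frob_\fp;\mathcal F_{\bar\fp})}.
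\]
Let $\abs u\leq q^{-1-\varepsilon}$. Since $\abs{A(\fp)}\leq(r-1)\abs\fp$, the first product has absolute value at most $r^{\omega(D\OO)}\ll X^\varepsilon$. For $\fp\nmid D$, the eigenvalues of $u^{\deg\fp}\Frob_\fp$ have absolute value at most $\abs\fp^{-1/2-\varepsilon}\leq2^{-1/2}$. By \eqref{eq:Ap}, the linear terms cancel in the factor at $\fp$, and this factor is $1+O(\abs\fp^{-1-2\varepsilon})$. So the second product converges uniformly and is $O(1)$.
\end{proof}

\begin{proposition}\label{prop:moment}
Let $V$ be a finite set of elements $v\in\OO$ with $\abs v\leq X$. For $F\leq X$, we have
\begin{equation}\label{eq:moment}
\sum_{\fg\in\mathcal G(F)}\ \sum_{x\in\OO/\rad\,\fg}\Bigl|\sum_{v\in V}\leg{x+v}{\fg}\Bigr|^{2j}\ll X^\varepsilon\bigl(F^2(\#V)^j+F(\#V)^{2j}\bigr).
\end{equation}
\end{proposition}
\begin{proof}
The complex conjugate of a residue symbol is its $(r-1)$-th power. So the left side of \eqref{eq:moment} is the sum of the left side of \eqref{eq:offdiag} over all tuples in $V^{2j}$, with $P$ given by \eqref{eq:P}. There are at most $j^{2j}(\#V)^j$ tuples in which no value occurs exactly once. Each of them contributes $O(F^2X^\varepsilon)$ by \eqref{eq:GF}. Lemma \ref{lem:offdiag} applies to all the other tuples.
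\end{proof}

\section{Exceptional moduli}\label{sec:short}

\subsection{}
In this section, we bound the number of moduli whose residue symbol is biased on some translate of an interval of $\oo$. We fix an integer $j\geq n$ and put
\begin{equation}\label{eq:delta}
\delta=\frac1{2j(j+1)}.
\end{equation}
We deal with $r$-free moduli first.

\begin{definition}\label{def:biased}
An $r$-free ideal $\fg$ of $\OO$ is called $Y$-biased if there exists $x\in\OO$ such that
\begin{equation}\label{eq:biased}
\Bigl|\sum_{a\in I(Y)}\leg{x+a}{\fg}\Bigr|\geq X^{-\delta}\,\#I(Y).
\end{equation}
\end{definition}

If $Z\leq Y$, then $I(Y)$ is a union of cosets of $I(Z)$. Hence a $Y$-biased ideal is also $Z$-biased.

\subsection{}
Put $H=X^{1/j}$ and $V=I(H)$. Since $j\geq n$, every $v\in V$ satisfies $\abs v\leq X$. For an $r$-free ideal $\fg$, we write
\[
S_\fg(y)=\sum_{v\in V}\leg{y+v}{\fg},\qquad
R(\fg)=\#\bigl\{y\in\OO/\rad\,\fg:\abs{S_\fg(y)}\geq\tfrac12X^{-\delta}\#V\bigr\}.
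\]
We have $(\#V)^j\gg X$ by \eqref{eq:RR}. For $F\leq X$, the right side of \eqref{eq:moment} is therefore $O(X^\varepsilon F(\#V)^{2j})$, and Proposition \ref{prop:moment} yields
\begin{equation}\label{eq:sumR}
\sum_{\fg\in\mathcal G(F)}R(\fg)\ll X^{2j\delta+\varepsilon}F.
\end{equation}
The following lower bound for $R(\fg)$ is the amplification step in the method of Burgess \cite{Burgess}, adapted to intervals in the subring $\oo$.

\begin{lemma}\label{lem:amplify}
Let $\fg$ be an $r$-free ideal whose radical $\ff$ satisfies $\abs\ff\leq X$, and put $\ff_0=\ff\cap\oo$. Suppose that $\fg$ is $Z$-biased, where $H^2\leq Z\leq\nm{\ff_0}^{1/2}$. Then
\[
R(\fg)\gg X^{-2\delta-\varepsilon}Z^2/H.
\]
\end{lemma}
\begin{proof}
Note that $\nm{\ff_0}\leq\abs\ff\leq X$. Let $B$ be the set of $b\in I(Z/H)$ which are prime to $\ff_0$, or equivalently to $\ff$. By \eqref{eq:RR} and inclusion--exclusion,
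\[
\#B=\#I(Z/H)\prod_{\fp\mid\ff_0}\bigl(1-\nm\fp^{-1}\bigr)+O\bigl(2^{\omega(\ff_0)}\bigr).
\]
The product is at least $2^{-\omega(\ff_0)}$, and $Z/H\geq X^{1/j}$. So the divisor bound gives
\begin{equation}\label{eq:B}
\#B\gg X^{-\varepsilon}Z/H.
\end{equation}

Choose $x$ as in Definition \ref{def:biased} for the length $Z$. For $b\in B$ we have $bV\subseteq I(Z)$, and hence
\[
X^{-\delta}\,\#I(Z)\,\#V\leq\Bigl|\sum_{a\in I(Z)}\sum_{v\in V}\leg{x+a+bv}{\fg}\Bigr|\leq\sum_{a\in I(Z)}\bigl|S_\fg\bigl((x+a)b^{-1}\bigr)\bigr|,
\]
where $b^{-1}$ is taken modulo $\ff$. As $\abs{S_\fg}\leq\#V$, there are at least $\frac12X^{-\delta}\#I(Z)\#B$ pairs $(a,b)\in I(Z)\times B$ for which the residue $(x+a)b^{-1}$ is counted by $R(\fg)$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
R(\fg)\cdot J\geq\bigl(\tfrac12X^{-\delta}\,\#I(Z)\,\#B\bigr)^2,
\end{equation}
where $J$ is the number of $(a,a',b,b')\in I(Z)^2\times B^2$ with
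\begin{equation}\label{eq:cong}
(x+a)b'\equiv(x+a')b\pmod\ff.
\end{equation}

Fix $b$ and $b'$. Let $(h,h')\in I(Z)^2$ be the difference of two solutions of \eqref{eq:cong}. Then $hb'-h'b$ lies in $\ff_0$ and has norm at most $Z^2/H<\nm{\ff_0}$, so it is zero. Thus $J$ is at most the number of solutions of $hb'=h'b$ in $I(Z)^2\times B^2$. There are $(\#B)^2$ solutions with $h=0$. For given $h\neq0$ and $b'$, there are $O(X^\varepsilon)$ pairs $(h',b)$ by the divisor bound. Therefore $J\ll X^\varepsilon\#I(Z)\#B$. The lemma follows from this bound, \eqref{eq:CS} and \eqref{eq:B}.
\end{proof}

\begin{proposition}\label{prop:biased}
Let $F\leq X$ and $Y\geq X^{2/j}$. The number of $Y$-biased ideals in $\mathcal G(F)$ is
\[
O\bigl(X^{2/j+\varepsilon}(F^{1/2}+F/Y^2)\bigr).
\]
\end{proposition}
\begin{proof}
For $\fg\in\mathcal G(F)$, the norm $F_0=\nm{\oo\cap\rad\,\fg}$ is a power of $p$ not exceeding $F$. It takes $O(\log X)$ values, so we may fix it. Let $T$ be the number of $Y$-biased $\fg\in\mathcal G(F)$ with this value of $F_0$. There are $O(F_0)$ choices for $\ff_0=\oo\cap\rad\,\fg$, and each of them leaves at most $r^{n\omega(\ff_0)}$ choices for $\fg$. Hence
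\begin{equation}\label{eq:T1}
T\ll X^\varepsilon F_0.
\end{equation}
If $F_0<X^{4/j}$, then $F_0\leq X^{2/j}F^{1/2}$ and \eqref{eq:T1} suffices.

Suppose $F_0\geq X^{4/j}$. Then Lemma \ref{lem:amplify} applies with $Z=\min(Y,F_0^{1/2})$. We combine it with \eqref{eq:sumR}. Since $(2j+2)\delta=1/j$, we obtain
\begin{equation}\label{eq:T2}
T\ll X^{(2j+2)\delta+\varepsilon}HF/Z^2=X^{2/j+\varepsilon}F/Z^2.
\end{equation}
If $Z=Y$, this is the required bound. If $Z=F_0^{1/2}$, the geometric mean of \eqref{eq:T1} and \eqref{eq:T2} gives $T\ll X^{1/j+\varepsilon}F^{1/2}$.
\end{proof}

\subsection{}
We next allow arbitrary moduli, and we allow a congruence condition on the variable of summation.

\begin{proposition}\label{prop:short}
Let $Y\geq X^{3/j}$. There is a set $\mathcal E$ of ideals of $\OO$ with
\begin{equation}\label{eq:Esize}
\#\mathcal E\ll X^{3/j}\bigl(X^{1/2}+X/Y^2\bigr)
\end{equation}
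which has the following property. For every ideal $\fw\notin\mathcal E$ with $\abs\fw\leq X$, every $x\in\OO$ and every ideal $\fa$ of $\oo$, we have
\begin{equation}\label{eq:short}
\sum_{b\in\fa\cap I(Y)}\leg{x+b}{\fw}\ll YX^{-\delta+\varepsilon}.
\end{equation}
\end{proposition}
\begin{proof}
Let $C_0$ be the constant of \ref{sub:count} and put $Y_1=Y/(C_0X^\delta)$. Then $Y_1\geq X^{2/j}$. Let $\mathcal E$ be the set of ideals of norm at most $X$ of the form $\fg_1\fg_2\fd^r$, where $\fg_1$ divides $a^{r-1}\OO$ for some non-zero $a\in I(C_0X^\delta)$, and $\fg_2$ is $r$-free and $Y_1$-biased. There are $O(X^{\delta+\varepsilon})$ choices for $\fg_1$. If $\fg_2\in\mathcal G(F)$, there are $O((X/F)^{1/2})$ choices for $\fd$. Summing the bound of Proposition \ref{prop:biased} over $F$, we get
\[
\#\mathcal E\ll X^{\delta+2/j+\varepsilon}\bigl(X^{1/2}+X/Y_1^2\bigr)\ll X^{3\delta+2/j+\varepsilon}\bigl(X^{1/2}+X/Y^2\bigr).
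\]
This implies \eqref{eq:Esize}, because $3\delta<1/j$.

Now let $\fw\notin\mathcal E$ with $\abs\fw\leq X$. Write $\fw=\fg\fd^r$ with $\fg$ $r$-free. For $z\in\OO$ we have
\[
\leg z\fw=\leg z\fg\sum_{\fe\mid\fd,\ z\in\fe}\mu(\fe).
\]
For each divisor $\fe$ of $\fd$, the set of $b\in\fa\cap I(Y)$ with $x+b\in\fe$ is empty or a coset of $(\fa\cap\fe)\cap I(Y)$. There are $O(X^\varepsilon)$ such divisors. So it is enough to prove
\begin{equation}\label{eq:shortg}
\sum_{b\in\fa\cap I(Y)}\leg{x+b}{\fg}\ll YX^{-\delta}
\end{equation}
for all $x\in\OO$ and all ideals $\fa$ of $\oo$.

If $\nm\fa>X^\delta$, then \eqref{eq:shortg} follows from \eqref{eq:RR}. Otherwise, choose a non-zero $a\in\fa$ with $\nm a\leq C_0X^\delta$. Then $aI(Y_1)$ is a subgroup of $\fa\cap I(Y)$. Write $\fg=\fg_1\fg_2$, where every prime factor of $\fg_1$ divides $a$ and $\fg_2$ is prime to $a$. Since $\fg_1$ divides $a^{r-1}\OO$ and $\fw\notin\mathcal E$, the ideal $\fg_2$ is not $Y_1$-biased. For every $y\in\OO$ we have
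\[
\sum_{b\in I(Y_1)}\leg{y+ab}{\fg}=\leg{y}{\fg_1}\leg{a}{\fg_2}\sum_{b\in I(Y_1)}\leg{ya^{-1}+b}{\fg_2},
\]
with $a^{-1}$ taken modulo $\fg_2$. The right side has absolute value less than $X^{-\delta}\#I(Y_1)$. Summing over the cosets of $aI(Y_1)$ in $\fa\cap I(Y)$, we obtain \eqref{eq:shortg}.
\end{proof}

\section{Spin of primes}\label{sec:spin}

\subsection{}\label{sub:final}
In this section, we assume $n\geq3$ and prove Theorem \ref{thm:intro}. We take $j=7n$, so that
\[
\delta=\frac1{14n(7n+1)}.
\]
We fix a class $c\in K_\infty^\times/U^1$ and put $X=\abs c$. The set $c\cap\OO$ has $O(X)$ elements, and it is stable under translation by any $b\in\OO$ with $\abs b<X$. We begin with the linear sums.

\begin{proposition}\label{prop:typeI}
For every ideal $\fn$ of $\OO$ and every $\alpha_1\in\OO$, we have
\begin{equation}\label{eq:typeI}
\sum_{\substack{\alpha\in c\cap\OO\\ \alpha\equiv\alpha_1\bmod\fn}}s(\alpha)\ll X^{1-\delta+\varepsilon},
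\end{equation}
uniformly in $\fn$ and $\alpha_1$.
\end{proposition}
\begin{proof}
Put $Y=\frac12X^{1/n}$, so that $Y\geq X^{3/j}$. Let $\mathcal E$ be the set given by Proposition \ref{prop:short}. The set $c\cap\OO$ is a union of $O(X/Y)$ cosets of $I(Y)$. The element $W=\alpha-\sigma\alpha$ is constant on each coset, and $\abs W\leq X$. If $W=0$, then $s$ vanishes on the coset.

Consider first the $\alpha$ with $W\neq0$ and $W\OO\in\mathcal E$. An ideal has $O(1)$ generators. Two elements of $c\cap\OO$ with the same $W$ differ by an element of $I(X^{1/n})$. By \eqref{eq:Esize}, the number of these $\alpha$ is
\[
\ll X^{1/n}\,\#\mathcal E\ll X^{\frac3{7n}}\bigl(X^{\frac12+\frac1n}+X^{1-\frac1n}\bigr)\ll X^{1-\frac1{14n}}\leq X^{1-\delta}.
\]
Here we used $\frac12+\frac1n\leq1-\frac1{2n}$, which holds because $n\geq3$.

Now consider a coset with $W\neq0$ and $W\OO\notin\mathcal E$. Its elements congruent to $\alpha_1$ modulo $\fn$, if there are any, form a set $\alpha+(\fa\cap I(Y))$ with $\fa=\fn\cap\oo$. For $b\in I(Y)$, we have $\sigma(\alpha+b)=\sigma\alpha+b$, and this element has the same class modulo $U^1$ as $\sigma\alpha$. By \eqref{eq:rec},
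\begin{equation}\label{eq:line}
s(\alpha+b)=\leg{\alpha+b}{\sigma\alpha+b}=\leg{W}{\sigma\alpha+b}=\chi(\langle W,\sigma\alpha\rangle)\leg{\sigma\alpha+b}{W}.
\end{equation}
By \eqref{eq:short}, the coset contributes $O(YX^{-\delta+\varepsilon})$. Summing over the cosets gives \eqref{eq:typeI}.
\end{proof}

\subsection{}\label{sub:an}
We turn to the bilinear sums. Fix an ideal $\fq$ of $\OO$ and an element $\alpha_0\in\OO$ prime to $\fq$. Since $\OO^\times=\Fq^\times$ meets $U^1$ trivially, an ideal has at most one generator in $c$. For an ideal $\fn$, we put
\[
a(\fn)=\begin{cases}s(\alpha)&\text{if $\fn=\alpha\OO$ with $\alpha\in c$ and $\alpha\equiv\alpha_0\bmod\fq$},\\0&\text{otherwise.}\end{cases}
\]
Thus $a(\fn)=0$ unless $\abs\fn=X$. All estimates below are uniform in $\fq$ and $\alpha_0$. The next lemma expresses the twisted multiplicativity of the spin used in \cite{FIMR}, in a form which allows non-principal factors.

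\begin{lemma}\label{lem:twisted}
Let $\fp$ and $\fp_0$ be non-conjugate primes of $\OO$, neither of which is fixed by $\sigma$. Suppose that $\fp\fp_0^{-1}=\lambda\OO$ with $\lambda\in K^\times\cap U^1$. Let $\fm$ be an ideal prime to the conjugates of $\fp_0$ such that $\fm\fp_0=\alpha\OO$. Then
\begin{equation}\label{eq:twisted}
s(\alpha\lambda)=s(\alpha)\leg{\lambda}{\sigma\fp}\leg{\sigma\lambda}{\fp_0}\leg{\theta}{\fm},\qquad\text{where }\theta=\sigma(\lambda)\,\sigma^{-1}(\lambda)^\nu.
\end{equation}
\end{lemma}
\begin{proof}
We have $\alpha\lambda\OO=\fm\fp$. If $\fm$ and $\sigma\fm$ have a common factor, then $s(\alpha\lambda)=s(\alpha)=0$. If $\sigma\fp$ or $\sigma^{-1}\fp$ divides $\fm$, then $s(\alpha\lambda)=\leg\theta\fm=0$. In the remaining case, all the symbols below are defined and non-zero, and
\[
s(\alpha\lambda)=\leg{\alpha}{\sigma\fm}\leg{\lambda}{\sigma\fm}\leg{\alpha}{\sigma\fp}\leg{\lambda}{\sigma\fp}.
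\]
Since $\sigma\lambda\in U^1$, Theorem \ref{thm:rec} gives
\[
\leg{\alpha}{\sigma\fp}=\leg{\alpha}{\sigma\fp_0}\leg{\alpha}{\sigma\lambda}=\leg{\alpha}{\sigma\fp_0}\leg{\sigma\lambda}{\fm}\leg{\sigma\lambda}{\fp_0}.
\]
Finally, $\leg{\alpha}{\sigma\fm}\leg{\alpha}{\sigma\fp_0}=s(\alpha)$, and $\leg{\lambda}{\sigma\fm}=\leg{\sigma^{-1}\lambda}{\fm}^\nu$ by \eqref{eq:galois}.
\end{proof}

\begin{proposition}\label{prop:typeII}
Let $M$ and $L$ be powers of $q$ with $ML=X$. Let $f$ and $g$ be complex functions bounded by $1$ on the ideals and on the primes of $\OO$ respectively. Then
\begin{equation}\label{eq:typeII}
\sum_{\abs\fm=M}\sum_{\abs\fp=L}f(\fm)g(\fp)a(\fm\fp)\ll X^{1+\varepsilon}\bigl(L^{-1/2}+M^{-1/4}\bigr).
\end{equation}
\end{proposition}
\begin{proof}
The primes dividing $\fq$ contribute nothing. Since $\sigma^2\neq1$, a prime with $\sigma^2\fp=\fp$ is ramified over $\oo$ or has residue degree at least $2$ over $\oo$. There are $O(L^{1/2})$ such primes of norm $L$, and they contribute $O(XL^{-1/2})$. We discard both kinds of primes.

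Call two of the remaining primes equivalent if their quotient has a generator in $U^1$. There are $O(1)$ equivalence classes, since the degree zero part of the ray class group of modulus $\infty$ is finite. So we may restrict $\fp$ to one class. Fix a prime $\fp_0$ in it, and write $\fp\fp_0^{-1}=\lambda_\fp\OO$ with $\lambda_\fp\in U^1$. We discard the terms in which $\fp$ is conjugate to $\fp_0$ or $\fm$ is divisible by a conjugate of $\fp_0$. They contribute $O(M)=O(X/L)$.

The ideal $\fm\fp$ has a generator in $c$ if and only if $\fm\fp_0$ has a generator $\alpha_\fm$ in $c$. In that case, the generator of $\fm\fp$ is $\alpha_\fm\lambda_\fp$. We detect the condition $\alpha_\fm\lambda_\fp\equiv\alpha_0\bmod\fq$ by averaging $\xi(\alpha_\fm)\xi(\lambda_\fp)\overline{\xi(\alpha_0)}$ over the Dirichlet characters $\xi$ modulo $\fq$. Put $\theta_\fp=\sigma(\lambda_\fp)\sigma^{-1}(\lambda_\fp)^\nu$. In \eqref{eq:twisted}, every factor on the right except the last depends on only one of $\fm$ and $\fp$. It is therefore enough to bound
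\[
T=\sum_{\fm}\Bigl|\sum_\fp g'(\fp)\leg{\theta_\fp}{\fm}\Bigr|
\]
for an arbitrary function $g'$ bounded by $1$. Here $\fm$ runs over all ideals of norm $L^{-1}X=M$ which are prime to the conjugates of $\fp_0$. By the Cauchy--Schwarz inequality,
\[
T^2\ll M\sum_{\fp,\fp'}\Bigl|\sum_\fm\leg{\theta_\fp}{\fm}\overline{\leg{\theta_{\fp'}}{\fm}}\Bigr|.
\]
There are $O(L)$ pairs of conjugate primes, and for these the inner sum is $O(M)$. For any other pair, $\theta_\fp/\theta_{\fp'}$ has valuation $1$ at $\sigma\fp$, because $\sigma\fp\neq\sigma^{-1}\fp$. We apply Lemma \ref{lem:hecke} to this element, taking for $\Sigma$ the conjugates of $\fp_0$ together with $\sigma^{\pm1}\fp$ and $\sigma^{\pm1}\fp'$. It bounds the inner sum by $O(M^{1/2}X^\varepsilon)$. Hence
\[
T^2\ll M^2L+M^{3/2}L^2X^\varepsilon,
\]
which gives \eqref{eq:typeII}.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
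Let $K$ be a global function field with field of constants $\Fq$, let $\sigma$ be an automorphism of $K$ of order $n\geq3$, and let $\infty$ be a place fixed by $\sigma$. Let $\chi$ be a non-trivial character of $\Fq^\times$, let $\fq$ be an ideal of $\OO$, and let $\alpha_0\in\OO$ be prime to $\fq$. For every $c\in K_\infty^\times/U^1$ with $\abs c=X$, we have
\begin{equation}\label{eq:main}
\sum_{\substack{\pi\in\mathcal P(c)\\ \pi\equiv\alpha_0\bmod\fq}}\chi(\spin(\pi))\ll X^{1-\frac1{1000n^2}},
\end{equation}
where the implied constant depends only on $(K,\sigma,\infty)$.
\end{theorem}
\begin{proof}
Let $\Lambda(\fn)=\deg\fp$ if $\fn$ is a positive power of a prime $\fp$, and $\Lambda(\fn)=0$ otherwise. There are $O(L^{1/2})$ proper prime powers of a given norm $L$. So $\sum_\fn\Lambda(\fn)a(\fn)$ equals $\log_qX$ times the left side of \eqref{eq:main}, up to an error $O(X^{1/2+\varepsilon})$.

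Put $U=X^{4\delta/9}$. Write $\mu=\mu_1+\mu_2$ and $\Lambda=\Lambda_1+\Lambda_2$, where the index $1$ denotes the restriction to ideals of norm at most $U$. Since $\Lambda*1=\deg$, we have Vaughan's identity \cite{Vaughan}
\begin{equation}\label{eq:vaughan}
\Lambda=\Lambda_1+\mu_1*\deg-\mu_1*\Lambda_1*1+(\mu_2*1)*\Lambda_2.
\end{equation}
We multiply by $a(\fn)$ and sum over $\fn$. The first term contributes nothing, as $U<X$.

For an ideal $\fd$, the conditions $\alpha\in\fd$ and $\alpha\equiv\alpha_0\bmod\fq$ are either incompatible or define one residue class modulo $\fd\cap\fq$. So Proposition \ref{prop:typeI} gives
\[
\sum_{\fd\mid\fn}a(\fn)\ll X^{1-\delta+\varepsilon},
\]
where the sum is over $\fn$. On the support of this sum, $\deg(\fn\fd^{-1})$ is constant. Hence the second and third terms of \eqref{eq:vaughan} contribute $O(U^2X^{1-\delta+\varepsilon})$.

In the last term, both $\mu_2*1$ and $\Lambda_2$ are supported on ideals of norm greater than $U$, and both are $O(X^\varepsilon)$ on ideals of norm at most $X$. There are $O(\log X)$ possible pairs of norms $(M,L)$ with $ML=X$. For each pair, the proper prime powers in the support of $\Lambda_2$ contribute $O(X^{1+\varepsilon}L^{-1/2})$, and Proposition \ref{prop:typeII} bounds the contribution of the primes. So the last term contributes $O(X^{1+\varepsilon}U^{-1/4})$.

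Altogether,
\[
\sum_\fn\Lambda(\fn)a(\fn)\ll X^{1+\varepsilon}\bigl(U^2X^{-\delta}+U^{-1/4}\bigr)\ll X^{1-\delta/9+\varepsilon}.
\]
For $n\geq3$, we have $\delta/9=1/(126n(7n+1))\geq1/(924n^2)$. Taking $\varepsilon$ small in terms of $n$, we obtain \eqref{eq:main}.
\end{proof}

\begin{corollary}\label{cor:equi}
Let $K,\sigma,\infty$ be as in Theorem \ref{thm:main}. For every $a\in\Fq^\times$ and every class $c$ with $\abs c=X$, we have
\[
\#\{\pi\in\mathcal P(c):\spin(\pi)=a\}=\frac{\#\mathcal P(c)}{q-1}+O\bigl(X^{1-\frac1{1000n^2}}\bigr).
\]
\end{corollary}
\begin{proof}
The spin of $\pi$ is zero only if $\sigma$ fixes $\pi\OO$. As in the proof of Proposition \ref{prop:typeII}, this happens for $O(X^{1/2})$ primes. The assertion follows from Theorem \ref{thm:main} and the orthogonality of the characters of $\Fq^\times$.
\end{proof}

\begin{corollary}\label{cor:res}
Let $\sigma$ be a ring automorphism of $\Fq[t]$ of order $n\geq3$, and let $a\in\Fq^\times$. The number of monic irreducible $P\in\Fq[t]$ of degree $N$ with $\Res(\sigma P,P)=a$ is
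\[
\frac{q^N}{(q-1)N}+O\bigl(q^{N(1-\frac1{1000n^2})}\bigr).
\]
\end{corollary}
\begin{proof}
The automorphism $\sigma$ fixes the place at infinity of $\Fq(t)$. Let $c$ be the class of $t^N$. Then $\mathcal P(c)$ is the set of monic irreducible polynomials of degree $N$, which has $q^N/N+O(q^{N/2})$ elements. For such a $P$, the leading coefficient $b$ of $\sigma P$ depends only on $N$, and $\Res(\sigma P,P)=b^N\spin(P)$. We conclude by Corollary \ref{cor:equi}.
\end{proof}

The translation $t\mapsto t+1$ has order $p$, so we obtain Corollary \ref{cor:intro}. Corollary \ref{cor:res} also applies to $t\mapsto\zeta t$ for $\zeta\in\Fq^\times$ of order at least $3$, and to the action on the coefficients of an automorphism of $\Fq$ of order at least $3$.

\begin{remark}\label{rem:two}
Theorem \ref{thm:main} is false for $n=2$. Let $q$ be odd, let $\chi$ be the quadratic character, and let $\sigma$ be the $\Fq$-automorphism of $\Fq[t]$ with $\sigma(t)=-t$. If $P$ is monic with roots $x_1,\ldots,x_N$, then
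\[
\spin(P)=\prod_{i,k}(-x_i-x_k)=2^NP(0)\Bigl(\prod_{i<k}(x_i+x_k)\Bigr)^2.
\]
The product in parentheses lies in $\Fq$. Hence $\chi(\spin(P))=\chi(2)^N$ for every $P\equiv1\bmod t$ with non-zero spin, and there is no cancellation in \eqref{eq:main} for $\fq=(t)$.
\end{remark}

\end{document}
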